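\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\medskip}
\newenvironment{rmk}{\medskip\noindent{\bf Remark.}}{\hfill$\Box$\medskip}
\newcommand{\BB}{\mathbb B}
\newcommand{\RR}{\mathbb R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\begin{document}
\sloppy
\title{Weitzenb\"ock Formulae, Ball Quotients,\\ and Holomorphic Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact quotient of the complex unit ball carries no non-singular holomorphic foliation of positive dimension and codimension. In particular, it has no holomorphic submersion onto a complex manifold of smaller positive dimension. This was previously known for surfaces, and for submersions whose target is a complex space form. More generally, we classify the non-singular holomorphic foliations on compact quotients of products of balls. The proof adapts LeBrun's method for estimating Weyl curvature, and bounds the degrees of subsheaves of the cotangent bundle.
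\end{abstract}

\section{Introduction}

A holomorphic foliation of a complex $n$-manifold $X$ is called {\em non-singular} if it is defined by an integrable holomorphic sub-bundle $F$ of the tangent bundle $T$. We write $p$ for the rank of $F$ and $q=n-p$ for the rank of the normal bundle $N=T/F$, and we always assume that $0<p<n$. The basic obstruction to such a structure is Bott's vanishing theorem \cite{bott,bb}:
\begin{equation}\label{bott}
c_{j_1}(N)\cdots c_{j_\ell}(N)=0 \ \mbox{ in } H^*(X,\RR)
\quad\mbox{whenever}\quad j_1+\cdots+j_\ell>q .
\end{equation}
This rules out non-singular foliations of projective space, because the cohomology ring there is so small. It is harder to exploit on a compact {\em ball quotient} $X=\BB^n/\Gamma$, where $\Gamma\subset PU(n,1)$ is a torsion-free cocompact lattice, since the cohomology of $X$ may be very large.

Do ball quotients ever carry non-singular foliations? Many of them map holomorphically onto manifolds of lower dimension \cite{dm,der}, but all known maps of this kind have critical points. For $n=2$, Liu \cite{liu} and Kapovich \cite{kap} proved that critical points are unavoidable, and Brunella \cite{bru} excluded non-singular foliations altogether. In higher dimensions, Koziarz and Mok \cite{km} excluded submersions onto ball quotients of lower dimension, and treated equivariant maps to complex space forms in the same way. Their argument uses the geometry of the target. To our knowledge, the question has remained open for $n\geq3$, both for foliations and for submersions with arbitrary target.

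We answer it by means of an idea from four-dimensional geometry. In \cite{lweyl}, LeBrun used the Weitzenb\"ock formula for a Seiberg-Witten spinor $\Phi$ to control the derivative of the $2$-form $\sigma(\Phi)$. He then inserted this form into a second Weitzenb\"ock formula, that of the Hodge Laplacian, and so obtained information about the Weyl curvature. We run the same two steps with the spinor replaced by the twisted holomorphic form which defines a subsheaf of $\Omega^1$. On a ball quotient, with canonical class $K$, the outcome is the following estimate.

\begin{main}\label{A}
For each $n\geq2$ there is an $\varepsilon(n)>0$ with the following property. If $X$ is a compact ball quotient of dimension $n$, then every coherent subsheaf $S\subset\Omega^1_X$ of rank $r$, $0<r<n$, satisfies
$$\frac{c_1(S)\cdot K^{n-1}}{K^n}\leq\frac{r(r+1)-\varepsilon(n)}{n(n+1)} .$$
\end{main}

The first Weitzenb\"ock formula alone gives the usual stability bound $r/n$. For surfaces, the bound $1/3$ follows from a lemma of Miyaoka \cite{miy}.

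We will see that (\ref{bott}) determines the degree of the conormal bundle of a non-singular foliation, and that the above ratio must then be exactly $q(q+1)/n(n+1)$. Thus no such foliation exists. With an additional convexity argument, we obtain a classification on a larger class of spaces.

\begin{main}\label{B}
Let $X$ be a compact complex manifold whose universal cover is $\BB^{n_1}\times\cdots\times\BB^{n_k}$. Then every non-singular holomorphic foliation of $X$ lifts to the foliation by fibers of the projection onto a product of some of the factors. In particular, a compact ball quotient has no non-singular holomorphic foliation.
\end{main}

The strategy of playing a Chern class identity against a curvature inequality comes from \cite{km}. There the inequality is the Schwarz lemma, which needs a negatively curved metric on the space of leaves. Theorem \ref{A} needs no transverse structure, and does not even assume integrability.

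Compactness is essential in Theorem \ref{B}, as we will see in \S\ref{ex}. In \S\ref{fib} we use the uniformity of $\varepsilon(n)$ to show that a map from a ball quotient to a curve must be singular by an amount proportional to the volume. We also deduce that no compact ball quotient of dimension $n\geq2$ is a smooth fiber bundle over a real surface. For the related problem of Chern slopes of Kodaira fibrations, which we do not consider, see \cite{cr,slope}.

\section{Curvature Estimates}

Let $(X,\omega)$ be a compact K\"ahler $n$-manifold, and let $d\nu$ be its volume measure, normalized to have total mass one. Our unitary frames $e_A$ of $T$ are dual to coframes for which $\omega=\sqrt{-1}\sum\theta^A\wedge\bar\theta^A$, and we set
$$R_{A\bar BC\bar D}=\langle R(e_A,\bar e_B)e_C,e_D\rangle .$$
The metric of the ball is scaled so that
\begin{equation}\label{ball}
R(u,\bar v)w=-\langle u,v\rangle w-\langle w,v\rangle u .
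\end{equation}

Fix a parallel sub-bundle $V\subset T$ of rank $m$; for ball quotients one simply takes $V=T$. From now on, the indices $A,B,C$ refer to a unitary frame of $V$. The splitting $T=V\oplus V^\perp$ decomposes $\omega$ as a sum $\omega_V+\omega_\perp$ of closed semi-positive forms. For a coherent sheaf $E$, put
$$\deg_VE=2\pi m\,\frac{\int c_1(E)\wedge\omega_V^{m-1}\wedge\omega_\perp^{n-m}}{\int\omega_V^m\wedge\omega_\perp^{n-m}}
=\int_X\sum_A\Theta(e_A,\bar e_A)\,d\nu ,$$
where $\Theta$ is the curvature of any Hermitian metric on $\det E$. This degree is additive in exact sequences. It is non-negative on effective divisors, and so does not decrease when a subsheaf is replaced by its saturation.

We need some standard facts about a saturated subsheaf $E$ of a Hermitian holomorphic vector bundle; cf.\ \cite{uy}. It is a sub-bundle away from an analytic set $Z$ of codimension at least two. On a suitable modification of $X$, this sub-bundle extends to a global one, whose first Chern class pushes forward to $c_1(E)$. Hence $\deg_VE$ may be computed from the induced metric on $X-Z$. For the same reason, the second fundamental form of $E$ is square-integrable. The orthogonal projection onto $E$ is bounded and $Z$ has real codimension at least four, so this projection belongs to the Sobolev space $L^2_1(X)$. Finally, curvature decreases in sub-bundles, and the curvature of $V^\perp$ vanishes in the directions of $V$. Therefore
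\begin{equation}\label{flat}
\deg_VE\leq0\quad\mbox{for every coherent subsheaf } E\subset(V^\perp)^* .
\end{equation}

Now let $S\subset V^*$ be a saturated subsheaf of rank $r>0$. The inclusion defines a holomorphic section $\Phi$ of $\Lambda^rV^*\otimes(\det S)^{-1}$, which takes the place of the spinor. The associated quadratic expression is the Hermitian endomorphism $P$ of $V$ given on $X-Z$ by
$$\langle Pu,v\rangle=\frac{\langle\iota_u\Phi,\iota_v\Phi\rangle}{|\Phi|^2}.$$
If $F\subset V$ is the annihilator of $S$, then $P$ is the orthogonal projection onto $F^\perp\subset V$. We write $P_{B\bar C}=\langle Pe_B,e_C\rangle$, and let
$$\varphi=\sqrt{-1}\sum P_{B\bar C}\,\theta^B\wedge\bar\theta^C$$
be the corresponding real $2$-form. In a frame adapted to $V=F^\perp\oplus F$, the indices $a,b$ will refer to $F^\perp$, and $j$ to $F$.

The sub-bundle $F$ is holomorphic, so
\begin{equation}\label{hol}
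(\nabla_{\bar u}P)(1-P)=0\quad\mbox{for all } u\in V .
\end{equation}
Since $P^2=P$, the derivative of $P$ interchanges $F$ and $F^\perp$. Thus $\beta_u:=\nabla_uP$ maps $F$ to $F^\perp$ and annihilates $F^\perp$; up to sign, it is the second fundamental form of $F$. The curvature of the quotient bundle $Q=V/F\cong F^\perp$ is given by
\begin{equation}\label{gauss}
\langle\Theta_Q(u,\bar u)x,x\rangle=\langle R(u,\bar u)x,x\rangle+|\beta_u^*x|^2 .
\end{equation}
We set $|\beta|^2=\sum_{A,B,C}|\nabla_AP_{B\bar C}|^2$, and
$$e(P)=\sum_{A<B}\sum_C\left|\nabla_AP_{B\bar C}-\nabla_BP_{A\bar C}\right|^2
+\sum_C\Big|\sum_B\nabla_{\bar B}P_{B\bar C}\Big|^2 .$$
Thus $e(P)$ vanishes exactly when $\varphi$ is closed and co-closed on each integral manifold of $V$.

\begin{thm}\label{identity}
Every saturated subsheaf $S\subset V^*$ satisfies
$$\deg_VS=-\int_X\sum_{a,b}R_{a\bar ab\bar b}\,d\nu-\int_Xe(P)\,d\nu .$$
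\end{thm}

\begin{proof}
Since $S=Q^*$ on $X-Z$, taking traces in (\ref{gauss}) and integrating gives
\begin{equation}\label{first}
\deg_VS=-\int_X\sum_{A,a}R_{A\bar Aa\bar a}\,d\nu-\int_X|\beta|^2\,d\nu .
\end{equation}
This is the integrated Bochner formula for $\log|\Phi|^2$, and it involves only the Ricci curvature.

We evaluate the last term with the Weitzenb\"ock formula for $\varphi$. Suppose first that $P$ is an arbitrary smooth Hermitian endomorphism of $V$, and define $|\beta|^2$ and $e(P)$ as above. Expanding the squares, we have
$$|\beta|^2-e(P)=\sum_{A,B,C}\left(\nabla_AP_{B\bar C}\,\nabla_{\bar B}P_{C\bar A}
-\nabla_{\bar B}P_{B\bar C}\,\nabla_AP_{C\bar A}\right).$$
Because $V$ is parallel, we may integrate by parts in its directions. Hence
\begin{eqnarray*}
\int_X\left(|\beta|^2-e(P)\right)d\nu
&=&\int_X\sum_{A,B,C}\left(\nabla_A\nabla_{\bar B}P_{B\bar C}-\nabla_{\bar B}\nabla_AP_{B\bar C}\right)P_{C\bar A}\,d\nu\\
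&=&\int_X\sum_{A,B}\big\langle[R(e_A,\bar e_B),P]e_B,\,Pe_A\big\rangle\,d\nu .
\end{eqnarray*}
The first and last expressions are continuous in the $L^2_1$ norm, so they also agree for our projection $P$. For this choice, the last integrand is
$$\sum_{a,b}R_{a\bar bb\bar a}-\sum_{a,B}R_{a\bar BB\bar a}=-\sum_{a,j}R_{j\bar ja\bar a},$$
by the K\"ahler symmetries of $R$. Therefore
\begin{equation}\label{second}
\int_X|\beta|^2\,d\nu=\int_Xe(P)\,d\nu-\int_X\sum_{a,j}R_{j\bar ja\bar a}\,d\nu .
\end{equation}
When (\ref{second}) is substituted into (\ref{first}), the mixed curvature terms cancel.
\end{proof}

\begin{rmk}
Let $X$ be a K\"ahler-Einstein surface of scalar curvature $s<0$, and take $V=T$ and $r=1$. Then $\Phi$ is a negative spinor for a spin$^c$ structure, and the primitive part of $\varphi$ is a constant multiple of $\sigma(\Phi)/|\Phi|^2$. If $\psi$ is this anti-self-dual form rescaled to unit length, then $R_{a\bar aa\bar a}=\frac s6+\frac12W_-(\psi,\psi)$. Theorem \ref{identity} thus implies
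$$\int_X\Big(\frac23|s|+2\sqrt{\frac23}\,|W_-|\Big)\,d\mu\geq8\pi\,c_1(S)\cdot[\omega],$$
where $d\mu$ is the Riemannian volume form. The integrand is the one in the sharpened version \cite{lric} of the Weyl estimate of \cite{lweyl}, for the reversed orientation.

For sub-bundles, (\ref{second}) is a K\"ahler form of Walczak's integral formula \cite{wal}, which Svensson \cite{sv} applied to holomorphic distributions. Related integral formulae for subsheaves of $\Omega^r$ are used in positive curvature in \cite{zz}.
\end{rmk}

On the ball, the curvature term in Theorem \ref{identity} is the constant $r(r+1)$. The remaining term cannot vanish, even locally; compare the equality case of the Schwarz lemma in \cite{km}.

\begin{lem}\label{local}
Let $F$ be a holomorphic sub-bundle of the tangent bundle of a non-empty open set in $\BB^m$, with $0<\mbox{\rm rank}\,F<m$. Then the associated form $\varphi$ is not closed.
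\end{lem}

\begin{proof}
If $d\varphi=0$, then $\beta_uv=\beta_vu$ for all $u,v$. For sections $u,v$ of $F$ we have $\beta_uv=-P\nabla_uv$, so $F$ is integrable. The form $\varphi$ is closed and has kernel $F$, so it is pulled back from the local space of leaves. It follows that the Hermitian holomorphic bundle $Q$ is trivial along any small leaf $Y$. For $u\in F$ and $x\in F^\perp$, equations (\ref{ball}) and (\ref{gauss}) now give
\begin{equation}\label{unitary}
|\beta_u^*x|^2=|u|^2|x|^2 .
\end{equation}

Let $\xi$ be a constant unit section of $Q^*$ along $Y$, and set $\alpha(u,v)=\xi(\beta_uv)$ for $u,v\in TY$. By (\ref{ball}), $R(u,\bar v)w$ is tangent to $Y$ whenever $u,v,w$ are. The Codazzi equation therefore says that $\alpha$ is holomorphic. By (\ref{unitary}), its matrix in any unitary frame is unitary. Hence $\det\alpha$ is a holomorphic section of $K_Y^2$ of constant non-zero length, and $Y$ is Ricci-flat. But the Gauss equation shows that every positive-dimensional complex submanifold of the ball has negative Ricci curvature.
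\end{proof}

A compactness argument turns this into a uniform statement. Consider a compact quotient
\begin{equation}\label{quot}
X=(\BB^{n_1}\times\cdots\times\BB^{n_k})/\Gamma,\qquad
\Gamma\subset G=\prod_iPU(n_i,1),
\end{equation}
by a torsion-free lattice. The factors define parallel splittings $T=\bigoplus T_i$ and $\Omega^1=\bigoplus\Omega_i$. We write $\deg_i$ for $\deg_{T_i}$.

\begin{prop}\label{gap}
Let $X$ be as in (\ref{quot}), and let $S\subset\Omega_i$ be a coherent subsheaf of rank $r$. Then $\deg_iS\leq r(r+1)$. If $0<r<n_i$, then
$$\deg_iS\leq r(r+1)-\varepsilon(n_i),$$
where $\varepsilon(n_i)>0$ depends only on $n_i$.
\end{prop}

\begin{proof}
We may assume that $S$ is saturated and that $r>0$. Put $V=T_i$ and $m=n_i$. By (\ref{ball}), Theorem \ref{identity} and equation (\ref{second}) become
$$\deg_iS=r(r+1)-\int_Xe(P)\,d\nu,\qquad
\int_X|\beta|^2d\nu=r(m-r)+\int_Xe(P)\,d\nu .$$
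This proves the first assertion. If the second fails for some $m$, there are quotients $X_\ell$ and saturated subsheaves $S_\ell$, of one fixed rank $r$ with $0<r<m$, such that $\int e(P_\ell)\,d\nu\leq1/\ell$. The non-negative function
$$f_\ell=|\beta_\ell|^2+\ell\,e(P_\ell)$$
then has mean at most $r(m-r)+2$.

For a point $x$ of the universal cover, let $U_x$ be the geodesic ball of radius one about $x$ in the copy of $\BB^m$ through $x$. Right translations preserve the Haar measure of $\Gamma\backslash G$. So if we average $f_\ell$ over $U_x$, and then average the result over $X_\ell$, we recover the mean of $f_\ell$. Moreover, Fubini's theorem shows that $P_\ell$ restricts to an element of $L^2_1(U_x)$ for almost every $x$. We may therefore choose such a point $x_\ell$ for which the average of $f_\ell$ over $U_{x_\ell}$ is at most $r(m-r)+2$.

Identify all the $U_{x_\ell}$ with one ball $U\subset\BB^m$ by holomorphic isometries. The $P_\ell$ are then bounded in $L^2_1(U)$, and $\int_Ue(P_\ell)\to0$. A subsequence converges to a limit $P$ weakly in $L^2_1$, strongly in $L^2$, and almost everywhere. Thus $P$ is almost everywhere an orthogonal projection of rank $r$. Its form $\varphi$ is weakly closed and co-closed, and so is smooth by elliptic regularity. Equation (\ref{hol}) passes to the limit, since its left side is the product of a weakly and a strongly convergent sequence in $L^2$. Hence $\ker P$ is a holomorphic sub-bundle with $d\varphi=0$, contrary to Lemma \ref{local}.
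\end{proof}

\setcounter{main}{0}
\begin{main}
If $X$ is a compact ball quotient of dimension $n$, every coherent subsheaf $S\subset\Omega^1_X$ of rank $r$, $0<r<n$, satisfies
$$\frac{c_1(S)\cdot K^{n-1}}{K^n}\leq\frac{r(r+1)-\varepsilon(n)}{n(n+1)} .$$
\end{main}

\begin{proof}
The class $K$ is a positive multiple of $[\omega]$, so the left side is $\deg_TS/\deg_TK$. By (\ref{ball}), $\deg_TK=n(n+1)$. Now apply Proposition \ref{gap} with $k=1$.
\end{proof}

\section{Holomorphic Foliations}

So far, $S$ has been an arbitrary subsheaf. Integrability and the absence of singularities enter only through characteristic classes. Let $X$ be as in (\ref{quot}), of dimension $n=\sum n_i$, and put $h_i=[\omega_{T_i}]/2\pi$. The curvature (\ref{ball}) is the negative of that of projective space, so
$$c(\Omega^1)=\prod_i(1+h_i)^{n_i+1},\qquad h_i^{n_i+1}=0,\qquad\int_X\prod_ih_i^{n_i}>0 .$$
A non-singular foliation gives an identity
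\begin{equation}\label{whitney}
c(F^*)=c(\Omega^1)\,c(N^*)^{-1}.
\end{equation}
Assign degree $d$ to $H^{2d}(X,\RR)$. Then $c(F^*)$ has degree at most $p$, while $c(N^*)^{-1}$ has degree at most $q$ by (\ref{bott}). For a single ball, (\ref{whitney}) thus resembles a Pad\'e approximation to $(1+t)^{n+1}$. These approximants are classical, and we derive the properties we need.

\begin{lem}\label{pade}
Let $p,q\geq0$ be integers with $p+q=m\geq1$. There are real polynomials $\rho_{p,q}$ and $\tau_{p,q}$, of degrees exactly $p$ and $q$, such that
$$\rho_{p,q}(t)\equiv(1+t)^{m+1}\,\tau_{p,q}(t)\pmod{t^{m+1}},$$
the leading coefficient of $\rho_{p,q}$ is positive, and
$$\rho_{p,q}(0)=1,\qquad\rho_{p,q}'(0)=m+1-\frac{q(q+1)}m .$$
\end{lem}

\begin{proof}
Let $C^{-1}=\int_0^1u^q(1-u)^m\,du$, and consider the polynomial
$$I(t)=C\int_0^{1+t}(1+t-u)^p\,u^q(1-u)^q\,du .$$
The substitution $u=(1+t)v$ shows that $I=(1+t)^{m+1}\tau_{p,q}$, where
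$$\tau_{p,q}(t)=C\int_0^1(1-v)^p\,v^q\,(1-v-tv)^q\,dv$$
has degree exactly $q$. On the other hand, the substitution $u=1+tv$ shows that the part of the integral from $1$ to $1+t$ is divisible by $t^{m+1}$. The remaining part is
$$\rho_{p,q}(t)=C\int_0^1(1-u+t)^p\,u^q(1-u)^q\,du ,$$
which has degree $p$, positive coefficients, and constant term $1$. Evaluating two beta integrals, we find
$$\rho_{p,q}'(0)=p\,\frac{\int_0^1u^q(1-u)^{m-1}du}{\int_0^1u^q(1-u)^mdu}
=\frac{(m-q)(m+q+1)}m=m+1-\frac{q(q+1)}m .$$
\end{proof}

\begin{lem}\label{degree}
Let $X$ be as in (\ref{quot}), and let $N$ be the normal bundle of a non-singular holomorphic foliation of codimension $q$. Then there are real numbers $x_1,\ldots,x_k\geq0$ such that
$$\sum_ix_i=q\qquad\mbox{and}\qquad\deg_iN^*\geq x_i(x_i+1)\ \mbox{ for every } i .$$
If $k=1$, then $\deg_TN^*=q(q+1)$.
\end{lem}

\begin{proof}
The $h_i$ generate a subring
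$$\mathcal R\cong\RR[h_1,\ldots,h_k]/(h_1^{n_1+1},\ldots,h_k^{n_k+1})$$
of $H^{\rm even}(X,\RR)$, on which the intersection pairing is non-degenerate. Define $\Pi:H^{\rm even}(X,\RR)\to\mathcal R$ by requiring that $\int\Pi(\alpha)\gamma=\int\alpha\gamma$ for all $\gamma\in\mathcal R$. This projection is $\mathcal R$-linear and preserves degrees. By the definition of $\deg_i$,
\begin{equation}\label{proj}
\Pi(c_1(E))=\sum_i\frac{\deg_iE}{n_i}\,h_i .
\end{equation}

For a multi-index $\bp=(p_1,\ldots,p_k)$ with $0\leq p_i\leq n_i$, set $q_i=n_i-p_i$ and $\bq=(q_1,\ldots,q_k)$, and define
$$\rho_\bp=\prod_i\rho_{p_i,q_i}(h_i),\qquad\tau_\bp=\prod_i\tau_{p_i,q_i}(h_i).$$
By Lemma \ref{pade}, $\rho_\bp=c(\Omega^1)\tau_\bp$. Modulo terms of lower degree, $\rho_\bp$ is a positive multiple of the monomial $h^\bp$, and $\tau_\bp$ is a non-zero multiple of $h^\bq$. So the space of elements of $\mathcal R$ of degree at most $d$ has the two bases
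$$\{\rho_\bp:|\bp|\leq d\}\qquad\mbox{and}\qquad\{\tau_\bp:|\bq|\leq d\} .$$
Since $c(\Omega^1)$ is a unit of $\mathcal R$, applying $\Pi$ to (\ref{whitney}) gives expansions
$$\Pi(c(F^*))=\sum_\bp\mu_\bp\,\rho_\bp,\qquad
\Pi(c(N^*)^{-1})=\sum_\bp\mu_\bp\,\tau_\bp$$
with the same real coefficients. If $\mu_\bp\neq0$, the first expansion requires $|\bp|\leq p$. By (\ref{bott}), the second requires $|\bq|\leq q$. As $|\bp|+|\bq|=n=p+q$, we must have $|\bp|=p$ and $|\bq|=q$.

The terms of degree zero in the first expansion give $\sum\mu_\bp=1$. We also have $c_1(N^*)=\sum(n_i+1)h_i-c_1(F^*)$. So the terms of degree one, together with (\ref{proj}) and Lemma \ref{pade}, give
\begin{equation}\label{mean}
\deg_iN^*=\sum_\bp\mu_\bp\,q_i(q_i+1).
\end{equation}
If $k=1$, only one coefficient is non-zero, and the proof is complete.

For general $k$, we claim that every $\mu_\bp$ is non-negative. When $|\bp|=p$, the terms of degree $p$ show that $\mu_\bp$ is a positive multiple of $\int c_p(F^*)h^\bq$. Since $c_1(\Omega_i)=(n_i+1)h_i$, this is in turn a positive multiple of the top Chern number of the rank-$n$ bundle
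$$F^*\oplus\bigoplus_i(\det\Omega_i)^{\oplus q_i}.$$
This bundle is Griffiths semi-positive, because each $\Omega_i$ is so and $F^*$ is a quotient of $\Omega^1$. It is therefore nef. The top Chern number of a nef bundle on a compact K\"ahler manifold is non-negative \cite[Theorem 2.5]{dps}, which proves the claim.

Now put $x_i=\sum_\bp\mu_\bp q_i$. These numbers are non-negative and add up to $q$. The required inequality follows from (\ref{mean}) and the convexity of $x(x+1)$.
\end{proof}

It remains to compare these lower bounds with the upper bounds of \S2.

\begin{main}
Let $X$ be a compact complex manifold whose universal cover is $\BB^{n_1}\times\cdots\times\BB^{n_k}$. Then every non-singular holomorphic foliation of $X$ lifts to the foliation by fibers of the projection onto a product of some of the factors. In particular, a compact ball quotient has no non-singular holomorphic foliation.
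\end{main}

\begin{proof}
The group $G$ has finite index in the automorphism group of the product. After passing to a finite cover, we may thus assume that $X$ is as in (\ref{quot}). Let $S_i=N^*\cap\Omega_i$, the intersection being taken as sheaves, and let $r_i$ be its rank. Since $\bigoplus S_i\subset N^*$, we have $\sum r_i\leq q$.

The quotient $N^*/S_i$ injects into $\Omega^1/\Omega_i=(T_i^\perp)^*$, so $\deg_i(N^*/S_i)\leq0$ by (\ref{flat}). Lemma \ref{degree} and Proposition \ref{gap} therefore yield
$$x_i(x_i+1)\leq\deg_iN^*\leq\deg_iS_i\leq r_i(r_i+1).$$
Thus $x_i\leq r_i$ for every $i$. But $\sum x_i=q\geq\sum r_i$, so $x_i=r_i$, and all of these inequalities are equalities. By the second part of Proposition \ref{gap}, each $r_i$ is either $0$ or $n_i$.

Since $\sum r_i=q$, the bundle $N^*$ coincides on a dense open set with the sum of those $\Omega_i$ for which $r_i=n_i$. By continuity it does so everywhere. When $k=1$, this is incompatible with $0<q<n$.
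\end{proof}

\begin{cor}\label{maps}
Let $X=\BB^n/\Gamma$ be a compact ball quotient, and let $Y$ be any complex manifold of dimension $q$, with $0<q<n$.
\begin{enumerate}
\item No holomorphic submersion $\BB^n\to Y$ is equivariant for a holomorphic action of $\Gamma$ on $Y$.
\item Every holomorphic map $X\to Y$ has a non-empty critical set, of dimension at least $q-1$.
\item The tangent bundle of $X$ has no holomorphic line sub-bundle.
\end{enumerate}
\end{cor}

\begin{proof}
The fibers of an equivariant submersion would descend to a non-singular foliation of $X$. This proves the first statement, and shows that the critical set in the second is non-empty. That set is locally the locus where a $q\times n$ matrix of holomorphic functions drops rank, so its codimension is at most $n-q+1$. The third statement holds because a holomorphic line sub-bundle is always integrable.
\end{proof}

\section{Examples}\label{ex}

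Theorem \ref{B} fails for non-compact quotients of finite volume. Let $\zeta=e^{\pi\sqrt{-1}/3}$ and $E=\mathbb C/\mathbb Z[\zeta]$. The four elliptic curves
$$z=0,\qquad w=0,\qquad w=z,\qquad w=\zeta z$$
in $E\times E$ meet only at the origin. Blow up the origin and remove their proper transforms. The resulting surface is a ball quotient of finite volume, by Hirzebruch \cite{hir}. On the blow-up, the map $(z,w)\mapsto z$ has just one critical point, where the exceptional curve meets the proper transform of $z=0$. This point has been removed, so the open surface has a holomorphic submersion onto $E$.

The next example shows that Theorem \ref{A} is not far from optimal for surfaces. The Deligne-Mostow weights $(4,4,4,4,2)/9$ make the moduli space $\overline M_{0,5}$ into a compact ball quotient orbifold \cite{dm}. The four boundary curves $D_{i5}$ have order $3$, and the other six boundary curves have order $9$. Twelve of the fifteen intersection points have orders $(3,9)$, and three have orders $(9,9)$. Summing over strata, we find that the orbifold Euler characteristic is
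$$2-\frac43-\frac69+\frac{12}{27}+\frac3{81}=\frac{13}{27}.$$
Forgetting the fifth point defines an orbifold map to the sphere with three cone points of order $9$. Its general fiber is a sphere with four cone points of order $3$. Base and fiber thus both have Euler characteristic $-2/3$. On passing to compatible finite manifold covers, we obtain a ball quotient $X$ and a map $f:X\to\Sigma$ onto a curve, with smooth fiber $X_t$. The subsheaf $S=f^*K_\Sigma$ of $\Omega^1_X$ satisfies
$$\frac{c_1(S)\cdot K}{K^2}=\frac{\chi(\Sigma)\chi(X_t)}{3\chi(X)}=\frac4{13}.$$
For $n=2$, the best constant in Theorem \ref{A} therefore lies in the interval $[\frac4{13},\frac13)$. Our proof does not give a numerical value for $\varepsilon(n)$.

\section{Fibrations and Euler Characteristics}\label{fib}

Theorem \ref{B} used only the strictness of the degree estimate. In codimension one, its uniformity tells us how singular a fibration or foliation has to be. Recall that the Euler characteristic of a compact ball quotient is a non-zero multiple of its volume, with a factor depending only on the dimension.

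\begin{thm}\label{euler}
Let $X$ be a compact ball quotient of dimension $n\geq2$.
\begin{enumerate}
\item If $f:X\to\Sigma$ is a holomorphic map onto a compact Riemann surface, with smooth fiber $X_t$, then
$$\frac{\chi(\Sigma)\chi(X_t)}{\chi(X)}\leq1-\frac{\varepsilon(n)}2 .$$
If the critical points of $f$ are isolated, there are at least $\frac12\varepsilon(n)|\chi(X)|$ of them, counted with multiplicity.
\item If $n\geq3$, the same lower bound holds for the singular points of any codimension-one holomorphic foliation with isolated singularities.
\end{enumerate}
\end{thm}

\begin{proof}
Let $L$ be a line bundle with a non-zero map to $\Omega^1$, and write $h=[\omega]/2\pi$. We have $c_n(\Omega^1)=(n+1)h^n$ and $c_{n-1}(\Omega^1)=\binom{n+1}2h^{n-1}$. Hence (\ref{proj}) and Proposition \ref{gap} give
$$\frac{c_1(L)\cdot c_{n-1}(\Omega^1)}{c_n(\Omega^1)}=\frac{\deg_TL}2\leq1-\frac{\varepsilon(n)}2 .$$
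For $L=f^*K_\Sigma$, the left side equals $\chi(\Sigma)\chi(X_t)/\chi(X)$, because $X_t$ has trivial normal bundle.

Now suppose that $c_1(L)^2=0$, and that the section of $\Omega^1\otimes L^{-1}$ has isolated zeros. Their number, with multiplicity, is
$$c_n(\Omega^1\otimes L^{-1})=c_n(\Omega^1)-c_1(L)\cdot c_{n-1}(\Omega^1)\geq\frac{\varepsilon(n)}2\,|\chi(X)| .$$
This applies to $L=f^*K_\Sigma$. It also applies to the conormal line bundle of a foliation with finite singular set $Z$ when $n\geq3$. Indeed, $c_1(L)^2$ vanishes on $X-Z$ by (\ref{bott}), and $H^4(X,\RR)\to H^4(X-Z,\RR)$ is injective.
\end{proof}

Since the first inequality allows arbitrary singular fibers, it has a purely topological consequence. The case $n=2$, and the use of an infinite cover below, are due to Kapovich \cite{kap}.

\begin{cor}
A compact ball quotient of dimension $n\geq2$ is not the total space of a smooth fiber bundle over a closed real surface.
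\end{cor}

\begin{proof}
Suppose that $X\to\Sigma$ is such a bundle, with fiber $M$. After passing to finite covers, we may assume that $\Sigma$ is orientable and $M$ is connected. The base is not a torus, because $\chi(X)\neq0$. If it were a sphere, the contractible universal cover of $X$ would fiber over $S^2$. The fiber would be a manifold with the homology of the loop space of $S^2$, which is non-zero in every degree. So $\Sigma$ has genus at least two.

The surjection $\pi_1(X)\to\pi_1(\Sigma)$ has finitely generated kernel $\pi_1(M)$. On a compact K\"ahler manifold, every such surjection is induced by a holomorphic map $f:X\to\Sigma$ with connected fibers, for a suitable complex structure on $\Sigma$ \cite{cat,nr}. Let $\hat X$ be the cover of $X$ corresponding to the kernel. It is homotopy equivalent to $M$, and $f$ lifts to a proper map $\hat f$ from $\hat X$ to the disk.

Choose small disjoint closed disks $D_b$ about the critical values $b$ of $\hat f$, and points $t_b\in\partial D_b$. Excision gives
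$$H_*(\hat X,X_t;\RR)\cong\bigoplus_bH_*\big(\hat f^{-1}(D_b),\hat f^{-1}(t_b);\RR\big).$$
The summand indexed by $b$ has Euler characteristic $\chi(\hat f^{-1}(b))-\chi(X_t)$. If we take one $b$ from each orbit of $\pi_1(\Sigma)$, these numbers add up to $\chi(X)-\chi(\Sigma)\chi(X_t)$, which is non-zero by Theorem \ref{euler}. Some summand is therefore non-zero, and it occurs infinitely often. This is impossible, since $M$ and $X_t$ both have finite-dimensional homology.
\end{proof}

Theorem \ref{identity} holds on every compact K\"ahler manifold, but Lemma \ref{degree} depends on the particular Chern classes of the ball. Our argument leaves open whether Theorem \ref{B} extends to bounded symmetric domains with irreducible factors of higher rank.

\end{document}
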